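\documentclass{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb, enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[theorem]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\erfc}{\operatorname{erfc}}

\title{\textbf{Derivation of Smoluchowski's equation from coalescing Brownian spheres under a first moment condition on the radii}}
\author{Claude}
\date{Autonomous unpublished manuscript}

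\begin{document}

\maketitle

\begin{abstract}
We derive Smoluchowski's coagulation--diffusion equation from a system of Brownian spheres in $\R^3$ that obey the Stokes--Einstein law and coalesce at contact, conserving volume and center of mass. The initial cloud may be drawn from any stationary marked point process of finite intensity whose radii are bounded below and have finite mean. No independence or separation is assumed. We also prove uniqueness for the limit equation under the same moment condition.
\end{abstract}

\section{Introduction}

This article concerns the limit $\eps\to0$ of a system of about $1/\eps$ spherical particles in $\R^3$. A particle of mass $m\ge1$ has radius $R=\eps m^{1/3}$, and the centers evolve by
\begin{equation}\label{eq:model}
\begin{cases}
dX=\sqrt{2a(m)}\,dW & \text{between contacts},\\[2pt]
(X_1,m_1),(X_2,m_2)\ \longrightarrow\ \Big(\dfrac{m_1X_1+m_2X_2}{m_1+m_2},\,m_1+m_2\Big) & \text{if } |X_1-X_2|\le R_1+R_2.
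\end{cases}
\end{equation}
Different particles are driven by independent Brownian motions $W$. A newly formed sphere may overlap a third one, and then these two merge at once. The physical diffusivity is given by the Stokes--Einstein law $a(m)=a_0m^{-1/3}$.

The model goes back to Smoluchowski's theory of colloids \cite{Sm}. That theory predicts that the density $f(t,x,m)$ of particles of mass $m$ solves
\begin{equation}\label{eq:smol}
\partial_tf=a(m)\Delta_xf+\frac12\int_0^mK(m',m-m')f(m')f(m-m')\,dm'-f(m)\int_0^\infty K(m,m')f(m')\,dm',
\end{equation}
with the kernel
\begin{equation}\label{eq:kernel}
K(m,m')=4\pi\big(a(m)+a(m')\big)\big(m^{1/3}+m'^{1/3}\big).
\end{equation}
Up to scaling, the factor $4\pi(m^{1/3}+m'^{1/3})$ is the harmonic capacity of the ball that one center must reach in order to touch the other particle. The total capacity of the cloud is of order one, as in the critical regime for perforated domains.

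Our main result, Theorem \ref{thm:main}, proves this prediction globally in time. It applies, for instance, when the initial centers and radii form a stationary marked point process, restricted to a bounded set, whose mark measure $\lambda$ satisfies
\begin{equation}\label{eq:moment}
\int_1^\infty\rho\,d\lambda(\rho)<\infty.
\end{equation}
Here $\rho=m^{1/3}$ is the rescaled radius. Condition \eqref{eq:moment} says that the mean capacity per unit volume is finite. It allows initial overlaps and infinite mean mass. It is also natural for \eqref{eq:smol}: the initial collision rate $\int K(m,m')f_0(dm')$ is finite exactly when the radius has a finite first moment.

We recall what is known. Lang and Nguyen \cite{LN} derived the equation when neither the radius nor the diffusivity depends on the mass, and Sznitman \cite{Sz} treated identical spheres that annihilate at contact. Hammond and Rezakhanlou \cite{HR} allowed mass-dependent diffusivities in a model with soft interaction. There, nearby particles coagulate at a finite rate, the new particle takes the position of one of its parents, and the initial particles are independent. This model was extended to mass-dependent interaction ranges in \cite{R} and to continuous masses in \cite{YRH}; see the survey \cite{H}. The work closest to ours is that of Norris \cite{N1}, who considered coagulating spheres with the Stokes--Einstein law and presented a derivation in outline. In \cite{N2} he proved well-posedness of \eqref{eq:smol} under a condition that corresponds to a second moment of the radius. We know of no published complete derivation of \eqref{eq:smol} from \eqref{eq:model}, even for independent initial positions and equal initial masses.

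Our strategy comes from the homogenization of randomly perforated domains. Giunti, H\"ofer and Vel\'azquez \cite{GHV} separated isolated holes from clusters and discarded the clusters because their capacity is small. Ba\c{s}tu\u{g} \cite{B}, working on the Neumann sieve, showed by thinning that stationarity and the capacity moment suffice for this. The argument needs no description of the clusters, because capacity is subadditive.

In \eqref{eq:model} the large particles move and grow, and their paths depend on the particles they might absorb. We replace the subadditivity of capacity by a pointwise inequality, Lemma \ref{lm:merging}: the capacitary potential of a merged sphere is at most the sum of the potentials of its parents, with room to spare. This yields an interaction potential, in the spirit of Glimm's functional \cite{Gl}, which is a supermartingale and pays for every collision of a small particle with a large one. The remaining particles have genealogies of bounded size. We compare them with ``ghost'' particles that never disappear, and count collisions by hitting probabilities, as in the Wiener sausage approach of \cite{Sz}. Uniqueness under \eqref{eq:moment} is proved by duality with test functions that are holomorphic in the mass. For the spatially homogeneous equation, uniqueness under such a critical moment was obtained by a different method by Fournier and Lauren\c{c}ot \cite{FL}.

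The result has some limits. We assume that the masses are bounded below, and we obtain no rate of convergence. For diffusivities other than the Stokes--Einstein law, or for initial densities that are not dominated uniformly in space, we prove convergence only along subsequences.

The paper is arranged as follows. Section \ref{sec:prelim} collects facts on point processes and Brownian motion. In Section \ref{sec:main} we state the main result and deduce it from a law for the collisions, Theorem \ref{thm:collisions}, and a uniqueness theorem. Section \ref{sec:exceptional} shows that large and clustered particles are negligible. Section \ref{sec:ghosts} introduces the ghosts and computes the collision rate of the other particles. Theorem \ref{thm:collisions} is proved in Section \ref{sec:proof}, and uniqueness in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Stationary marked point processes}

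A marked point process on $\R^3$ is a random set $M$ of pairs $(y,\rho)\in\R^3\times(0,\infty)$ whose points $y$ are distinct and locally finite. It is stationary if its law is invariant under translations in $y$. If it also has finite intensity, its intensity measure is $dy\,d\lambda(\rho)$ for a finite measure $\lambda$. We write $d(y)$ for the distance from $y$ to the nearest other point. The next result is used only in Corollary \ref{co:stationary}.

\begin{theorem}[{\cite[Theorems 2.10 and 7.2]{B}}]\label{thm:ergodic}
Let $M$ be a stationary marked point process with finite intensity. There is a random measure $\xi$ on $(0,\infty)$ with mean $\lambda$ that has the following property. Let $B\subset\R^3$ be a bounded Borel set with nonempty interior and $|\partial B|=0$, and let $g\ge0$ be locally bounded and $\lambda$-integrable. Then, almost surely,
\[
\lim_{\ell\to0}\ \ell^3\sum_{\substack{(y,\rho)\in M\\ \ell y\in B}}g(\rho)=|B|\int g\,d\xi,
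\qquad
\lim_{\eta\to0}\ \lim_{\ell\to0}\ \ell^3\sum_{\substack{(y,\rho)\in M,\ \ell y\in B\\ \min\{d(y)/2,\,1/\rho\}<\eta}}g(\rho)=0.
\]
\end{theorem}

\subsection{Hitting estimates for Brownian motion}

Let $Y$ be a Brownian motion in $\R^3$ with generator $A\Delta$. In this subsection $A$ ranges over a compact subset of $(0,\infty)$, on which the constants depend. If $Y_0=y$ and $|y|>R$, the probability that $Y$ reaches $\overline{B(0,R)}$ by time $\theta$ is
\begin{equation}\label{eq:hit}
H=\frac{R}{|y|}\,\erfc\Big(\frac{|y|-R}{\sqrt{4A\theta}}\Big).
\end{equation}
This classical formula holds because $|y|H$ solves the heat equation on the half-line $|y|>R$. In particular,
\begin{equation}\label{eq:hitbound}
H\le \frac{C\eps}{|y|}\,e^{-c|y|^2/\theta}\qquad\text{if } R\le C\eps \text{ and } \eps^2\le\theta .
\end{equation}

We divide space-time into the \emph{cells}
\[
Q_{j,l}:=[j\eps^2,(j+1)\eps^2)\times\big(\eps l+[0,\eps)^3\big),\qquad j\in\mathbb N_0,\ l\in\mathbb Z^3.
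\]
A path \emph{visits} a cell if its graph meets the cell.

\begin{lemma}\label{lm:cells}
\begin{enumerate}[label=(\roman*)]
\item Let $j'\le j$ and $n=j-j'+1$. If $Y$ starts from a space-time point of $Q_{j',l'}$, it visits $Q_{j,l}$ with probability at most $Cn^{-3/2}e^{-c|l-l'|^2/n}$.
\item The number $V$ of cells that $Y$ visits during an interval of length $\theta\ge\eps^2$ satisfies $\E[V^2]\le C(\theta/\eps^2)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the strong Markov property, a path that visits $Q_{j,l}$ lies in $B(\eps l,3\eps)$ at time $(j+2)\eps^2$ with probability at least $c$. The time elapsed since the start is then between $n\eps^2$ and $(n+1)\eps^2$, so (i) follows from the formula for the Gaussian density.

The interval in (ii) meets at most $3\theta/\eps^2$ time slices. In each slice $Y$ visits at most $C(1+O/\eps)^3$ cells, where $O$ is its oscillation on the slice. All moments of $O/\eps$ are bounded, and Minkowski's inequality gives (ii).
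\end{proof}

\section{Statement of the main result}\label{sec:main}

\subsection{Notation}

We set $S:=\R^3\times[1,\infty)$ and write $\langle\mu,\varphi\rangle$ for $\int\varphi\,d\mu$. For a function $\varphi$ on $S$, let
\[
[\varphi](x,m,m'):=\varphi(x,m+m')-\varphi(x,m)-\varphi(x,m').
\]
The diffusivity $a:[1,\infty)\to(0,\infty)$ is continuous and bounded, and $K$ is given by \eqref{eq:kernel}. A particle $p$ has center $x_p$, mass $m_p$ and radius $R_p=\eps r_p$, where $r_p:=m_p^{1/3}$. The constants $C,c>0$ may vary between occurrences and never depend on $\eps$.

\subsection{Main result}

For each $\eps$ we are given deterministic initial particles $(x_i,m_i)\in S$, $i=1,\dots,N_\eps$, with centers in a fixed bounded set $U$. Let $d_i$ be the distance from $x_i$ to the nearest other center. Following \cite{B}, we define the thinned set of labels
\[
\cN_\eta:=\{i:\ d_i<\eta\,\eps^{1/3}\ \text{ or }\ r_i>1/\eta\},\qquad \eta>0.
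\]
Our assumptions are the following.
\begin{enumerate}[label=(A\arabic*)]
\item The measures $\mu^\eps_{\rm in}:=\eps\sum_i\delta_{(x_i,m_i)}$ converge weakly to a finite measure $f_0$ on $S$.
\item The quantity $\omega(\eta):=\limsup_{\eps\to0}\,\eps\sum_{i\in\cN_\eta}r_i$ tends to $0$ as $\eta\to0$.
\end{enumerate}
They imply that, for some $\Lambda<\infty$ and all small $\eps$,
\begin{equation}\label{eq:Lambda}
\eps N_\eps\le\eps\sum_ir_i\le\Lambda.
\end{equation}

To construct the dynamics, we take independent standard Brownian motions $W^I$, one for each nonempty $I\subset\{1,\dots,N_\eps\}$, and we denote their filtration by $(\mathcal F_t)$. The particle formed from the initial particles with labels in $I$ is driven by $W^I$. Whenever two closed balls intersect, also at time $0$, we select an intersecting pair by some fixed rule and merge it as in \eqref{eq:model}. We repeat this until the balls are disjoint. Each such binary step is called a \emph{merger}. There are fewer than $N_\eps$ mergers, so the process is defined for all times.

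Let $\mu^\eps_t:=\eps\sum_p\delta_{(x_p,m_p)}$, where $p$ runs over the particles present after all mergers at time $t$. We regard $\mu^\eps$ as a random element of the space $\mathcal X$ of measurable paths with values in the nonnegative measures on $S$ of mass at most $\Lambda$. These measures carry the vague topology, and $\mathcal X$ carries the topology of convergence in measure on bounded time intervals.

\begin{definition}\label{def:solution}
A family $(f_t)_{t\ge0}$ of nonnegative measures on $S$ with bounded total mass is a \emph{weak solution} of \eqref{eq:smol} with datum $f_0$ if $f_t=f(t,x,dm)\,dx$ for a.e.\ $t$, the measure
\[
\cC_f:=\tfrac12K(m,m')\,f(t,x,dm)\,f(t,x,dm')\,dx\,dt
\]
is finite, and for all $t\ge0$ and $\varphi\in C_c^\infty(S)$,
\begin{equation}\label{eq:weak}
\langle f_t,\varphi\rangle=\langle f_0,\varphi\rangle+\int_0^t\langle f_s,a\Delta_x\varphi\rangle\,ds+\int_{\{s\le t\}}[\varphi]\,d\cC_f .
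\end{equation}
\end{definition}

\begin{theorem}\label{thm:main}
Assume (A1) and (A2).
\begin{enumerate}[label=(\roman*)]
\item Every sequence $\eps\to0$ has a subsequence along which $\mu^\eps$ converges in law in $\mathcal X$. Every such limit is almost surely a weak solution of \eqref{eq:smol} with datum $f_0$.
\item Suppose in addition that $a(m)=a_0m^{-1/3}$ and that
\begin{equation}\label{eq:dominated}
f_0\le dx\,\lambda_0(dm)\quad\text{for a measure $\lambda_0$ with}\quad\int m^{1/3}\,d\lambda_0<\infty.
\end{equation}
Then there is exactly one weak solution $f$ with datum $f_0$, and for all $T>0$ and $\varphi\in C_c(S)$,
\[
\sup_{t\le T}\,|\langle\mu^\eps_t-f_t,\varphi\rangle|\to0\quad\text{in probability as }\eps\to0.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{co:stationary}
Let $M$ be a stationary marked point process with finite intensity and marks $\rho\ge1$ that satisfies \eqref{eq:moment}. Let $U$ be bounded and open with $|\partial U|=0$, and let $a(m)=a_0m^{-1/3}$. Take as initial particles the pairs $(\eps^{1/3}y,\rho^3)$ with $(y,\rho)\in M$ and $\eps^{1/3}y\in U$. Then the conclusion of Theorem \ref{thm:main}(ii) holds for almost every realization of $M$, with $f_0=\mathbf 1_U\,dx\,\lambda_0(dm)$, where $\lambda_0$ is the image of $\xi$ under $\rho\mapsto\rho^3$.
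\end{corollary}

\begin{proof}
Use Theorem \ref{thm:ergodic} with $\ell=\eps^{1/3}$. The second limit, with $B=U$ and $g(\rho)=\rho$, gives (A2). The first limit gives (A1) when it is applied to $U$ and its intersections with rational cubes, and to a countable convergence determining family of functions $g$. Finally, $\int\rho\,d\xi$ has finite expectation, so \eqref{eq:dominated} holds almost surely.
\end{proof}

\begin{remark}
Let $\eps=1/N$, and take the first $N$ terms of an i.i.d.\ sequence with law $f_0=f_0(x,dm)\,dx$, supported over $U$, with $\langle f_0,m^{1/3}\rangle<\infty$. Then (A1) and (A2) hold almost surely. Indeed, let $n(x)$ be the spatial density. The expected fraction of labels with $d_i<\eta\eps^{1/3}$ is asymptotically at most $\int\min\{1,\frac{4\pi}3\eta^3n\}\,n\,dx$, which vanishes as $\eta\to0$. Moving one point changes the number of these labels by at most a universal constant, so McDiarmid's inequality makes the bound almost sure. The radii are handled by the law of large numbers.
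\end{remark}

We record the mergers in the measure
\[
\cC^\eps:=\frac\eps2\sum_{\text{mergers}}\big(\delta_{(t,x,m,m')}+\delta_{(t,x,m',m)}\big),
\]
where $t$ is the time of the merger, $x$ is the center of the new particle, and $m,m'$ are the masses of the parents. Its total mass is at most $\Lambda$. We view it as a measure on $[0,\infty)\times\R^3\times[1,\infty]^2$ and use the vague topology. Theorem \ref{thm:main} rests on the next two results, which are proved in Section \ref{sec:proof} and in the appendix.

\begin{theorem}\label{thm:collisions}
Assume (A1) and (A2). Every sequence $\eps\to0$ has a subsequence along which $(\mu^\eps,\cC^\eps)$ converges in law to a pair $(\mu,\cC)$ such that, almost surely, $\mu_t=f(t,x,dm)\,dx$ for a.e.\ $t$ and $\cC=\cC_f$.
\end{theorem}

\begin{theorem}\label{thm:uniqueness}
Let $a(m)=a_0m^{-1/3}$, and let $f_0$ satisfy \eqref{eq:dominated} and have bounded support in $x$. Then \eqref{eq:smol} has at most one weak solution with datum $f_0$.
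\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For every $\eta$ we have $\eps\max_ir_i\le\eps/\eta+\eps\sum_{i\in\cN_\eta}r_i$, so $\eps\max_ir_i\to0$ by (A2). Hence all radii that ever occur are at most
\[
\bar R_\eps:=\eps\Big(\sum_ir_i^3\Big)^{1/3}\le\Lambda^{1/3}\big(\eps\max_ir_i\big)^{2/3}\to0.
\]
For $\varphi\in C_c^\infty(S)$, It\^o's formula gives
\begin{equation}\label{eq:ito}
\langle\mu^\eps_t,\varphi\rangle=\langle\mu^\eps_{\rm in},\varphi\rangle+\int_0^t\langle\mu^\eps_s,a\Delta_x\varphi\rangle\,ds+\int_{\{s\le t\}}[\varphi]\,d\cC^\eps+E^\eps_t .
\end{equation}
The error $E^\eps$ has two parts. One is a martingale with variance at most $C\eps t$. The other comes from evaluating $\varphi$ at the center of the new particle instead of at the centers of its parents, and it is at most $C\Lambda\bar R_\eps$. Thus $\sup_{t\le T}|E_t^\eps|\to0$ in probability.

Take a subsequence as in Theorem \ref{thm:collisions}. By Skorokhod's representation we may assume that it converges almost surely. The function $[\varphi]$ extends continuously to $\R^3\times[1,\infty]^2$ and has compact support there. Since $\cC_f$ charges no set $\{s=t\}$, both integrals in \eqref{eq:ito} converge locally uniformly in $t$. Therefore $\mu$ satisfies \eqref{eq:weak} for a.e.\ $t$. The right-hand side of \eqref{eq:weak} is continuous in $t$, so it holds for all $t$ after $\mu$ is modified on a null set of times. Also $\cC_f$ has mass at most $\Lambda$. This proves (i).

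In case (ii), Theorem \ref{thm:uniqueness} shows that the limit $(f,\cC_f)$ is deterministic and independent of the subsequence. Hence $(\mu^\eps,\cC^\eps)$ converges to it in probability. Subtracting \eqref{eq:weak} from \eqref{eq:ito} gives the uniform convergence for smooth $\varphi$, and then for $\varphi\in C_c(S)$ by \eqref{eq:Lambda} and density.
\end{proof}

\section{Analysis of the exceptional particles}\label{sec:exceptional}

From here until the end of Section \ref{sec:proof} we assume (A1) and (A2). We choose a decreasing sequence $\eta_k\to0$ with $k\,\omega(\eta_k)\to0$, and we set $t_0:=\eps^{2/3}$. This is the time a particle needs to diffuse over the typical distance between initial centers.

\begin{definition}\label{def:regular}
Let $k\in\mathbb N$. A label $i$ is \emph{isolated} if $i\notin\cN_{\eta_k}$. A particle is \emph{regular} if its mass is at most $k$, all its labels are isolated, and no merger in its history took place at a time $t\le t_0$. A merger is \emph{regular} if it takes place after $t_0$ between two regular particles. All other particles and mergers are \emph{exceptional}.
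\end{definition}

For $t\ge t_0$, let $\nu^{\eps,k}_t$ be the part of $\mu^\eps_t$ carried by the regular particles. For $t<t_0$ we set $\nu^{\eps,k}_t:=0$. Then $\nu^{\eps,k}\le\nu^{\eps,k+1}\le\mu^\eps$. The aim of this section is the following theorem.

\begin{theorem}\label{thm:negligible}
There are numbers $\beta_k\to0$ such that
\[
\limsup_{\eps\to0}\ \eps\,\E\big[\#\{\text{exceptional mergers}\}\big]\le\beta_k,
\qquad
\limsup_{\eps\to0}\ \E\Big[\sup_{t\ge t_0}\,(\mu^\eps_t-\nu^{\eps,k}_t)(S)\Big]\le\beta_k .
\]
\end{theorem}

Call a particle \emph{large} if its mass exceeds $k$, and \emph{small} otherwise. The main point is that large particles absorb few small ones. We prove this at the end of the section.

\begin{proposition}\label{pr:large}
Let $Z^\eps_k$ be the number of mergers between a small and a large particle. Then
\[
\lim_{k\to\infty}\ \limsup_{\eps\to0}\ \eps\,\E[Z_k^\eps]=0.
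\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:negligible}]
Consider the large particles that are present initially or are formed from two small ones. Their label sets are disjoint. Each set $I$ among them satisfies $\sum_{i\in I}r_i>k^{1/3}$, because $m\mapsto m^{1/3}$ is subadditive. By \eqref{eq:Lambda} there are at most $\Lambda k^{-1/3}/\eps$ such particles. This number bounds both the number of large particles at any time and the number of mergers between two large particles.

We turn to the small particles. Call $x_i+\sqrt{2a(m_i)}\,W^{\{i\}}_t$ the free path of the label $i$. Let $D$ consist of $\cN_{\eta_k}$ together with those isolated labels whose ball, moved along the free path, touches that of another isolated label by time $t_0$. The isolated centers are $\eta_k\sqrt{t_0}$-separated. By \eqref{eq:hitbound}, an isolated label $i$ belongs to $D$ with probability at most
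\[
C\sum_{j\ne i\ \text{isolated}}\frac{\eps}{|x_i-x_j|}\,e^{-c|x_i-x_j|^2/t_0}\le C\eps^{2/3},
\]
where $C$ and $c$ depend on $k$. Hence $\limsup_{\eps\to0}\eps\,\E[\#D]\le\omega(\eta_k)$.

Every small exceptional particle contains a label in $D$. Indeed, if all its labels are isolated, then the first merger in its history occurred by time $t_0$ and joined two initial particles on their free paths. For the same reason, every exceptional merger of two small particles involves a label in $D$. A given label takes part in at most $k$ mergers of two small particles, since each of them adds at least one unit of mass. So there are at most $k\,\#D$ exceptional mergers of this kind. The theorem follows with
\[
\beta_k:=\Lambda k^{-1/3}+k\,\omega(\eta_k)+\limsup_{\eps\to0}\eps\,\E[Z^\eps_k]. \qedhere
\]
\end{proof}

For two balls $p$ and $q$, define
\[
h(p,q):=\min\Big\{1,\frac{R_p+R_q}{|x_p-x_q|}\Big\}.
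\]
This is the capacitary potential of the ball of radius $R_p+R_q$, and it is the probability that $p$ and $q$ would ever touch if they were alone.

\begin{lemma}\label{lm:merging}
Let $p$ be the ball obtained by merging two intersecting closed balls $p_1$ and $p_2$. Then, for every ball $q$,
\begin{equation}\label{eq:merging}
R_p^{1/2}\,h(p,q)\le R_{p_1}^{1/2}\,h(p_1,q)+R_{p_2}^{1/2}\,h(p_2,q).
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may assume $R_p=1$. Write $R_j$ and $x_j$ for the radius and center of $p_j$, and set $s:=R_q$ and $\ell_j:=|x_j-x_q|$. Then
\[
R_1^3+R_2^3=1,\qquad x_p=R_1^3x_1+R_2^3x_2,\qquad |x_1-x_2|\le R_1+R_2.
\]

Suppose first that $\ell_j>R_j+s$ for $j=1,2$. Then $h(p_j,q)\ge(1+s)R_j/\ell_j$. H\"older's inequality gives
\[
R_1^2+R_2^2\le\Big(\sum_jR_j^{3/2}/\ell_j\Big)^{2/3}\Big(\sum_jR_j^3\ell_j^2\Big)^{1/3}.
\]
Let $L:=\max\{|x_p-x_q|,1+s\}\ge1$. Since $x_p$ is the center of mass,
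\[
\sum_jR_j^3\ell_j^2=|x_p-x_q|^2+R_1^3R_2^3|x_1-x_2|^2\le L^2\big(1+R_1^2R_2^2(R_1+R_2)^2\big)\le L^2(R_1^2+R_2^2)^3.
\]
The last step uses the identity
\[
(R_1^2+R_2^2)^3=(R_1^3+R_2^3)^2+R_1^2R_2^2\big((R_1+R_2)^2+2(R_1-R_2)^2\big).
\]
Thus $\sum_jR_j^{3/2}/\ell_j\ge1/L$, and the right-hand side of \eqref{eq:merging} is at least $(1+s)/L=h(p,q)$.

Suppose now that $\ell_1\le R_1+s$; the case $\ell_2\le R_2+s$ is symmetric. Then $h(p_1,q)=1$ and $\ell_2\le s+2R_1+R_2$, so $h(p_2,q)\ge R_2/(1+2R_1)$. With $u:=R_1^{1/2}\in(0,1)$, the right-hand side of \eqref{eq:merging} is at least $u+\sqrt{1-u^6}/(1+2u^2)$. Since $4u(1-u)\le1$,
\[
(1-u)(1+2u^2)^2=1-u+4u^2(1-u)+4u^4(1-u)\le1+u^3\le\frac{1-u^6}{1-u}.
\]
Hence $\sqrt{1-u^6}\ge(1-u)(1+2u^2)$, and the right-hand side of \eqref{eq:merging} is at least $1\ge h(p,q)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:large}]
Let $w(m):=\min\{1,(m/k)^{1/6}\}$. Both $w(m)m^{-1/6}$ and $m^{-1/6}$ are nonincreasing. So Lemma \ref{lm:merging} implies
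\begin{equation}\label{eq:twoforms}
w(m_p)h(p,q)\le\sum_{j=1,2}w(m_{p_j})h(p_j,q),\qquad h(p,q)\le\sum_{j=1,2}h(p_j,q).
\end{equation}
For any configuration of particles, define
\[
\Phi_p:=\sum_{q\ne p}w(m_q)\,h(p,q),\qquad G:=\sum_{p\ \text{small}}\min\{1,\Phi_p\}.
\]

Between mergers the balls are disjoint. There $h(p,q)$ is a bounded harmonic function of the Brownian motion $x_p-x_q$. Hence each $\Phi_p$ is a martingale on such a time interval, and $G$ is a supermartingale.

Consider next a merger of $p_1$ and $p_2$ into $p$. By the first inequality in \eqref{eq:twoforms}, $\Phi_q$ does not increase for any other particle $q$. If $p$ is small, then so are $p_1$ and $p_2$, and the second inequality gives
\[
\min\{1,\Phi_p\}\le\min\{1,\Phi_{p_1}\}+\min\{1,\Phi_{p_2}\}.
\]
If $p$ is large, it contributes no term to $G$. So $G$ never increases at a merger. If $p_1$ is small and $p_2$ is large, then $\Phi_{p_1}\ge w(m_{p_2})h(p_1,p_2)=1$, and $G$ drops by at least $1$. Optional stopping on the finitely many intervals between mergers now yields
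\[
\E[Z^\eps_k]\le G_{\rm in},
\]
where $G_{\rm in}$ is the value of $G$ for the initial particles, before any merger.

Fix $\eta\in(0,1)$, independently of $k$. A label $i\notin\cN_\eta$ has $r_i\le1/\eta$, and $x_i$ is at distance at least $\eta\eps^{1/3}$ from all other centers. Comparison with an integral over a neighborhood of $U$ gives, for every label $j$,
\[
\sum_{i\notin\cN_\eta,\ i\ne j}h(i,j)\le\eps\big(r_j+\eta^{-1}\big)\sum_{i\notin\cN_\eta,\ i\ne j}\frac1{|x_i-x_j|}\le C(\eta)\,r_j .
\]
Therefore $\eps G_{\rm in}\le\eps\,\#\cN_\eta+C(\eta)\,\eps\sum_jw(m_j)r_j$. We split the last sum according to whether $j\in\cN_{\eta'}$, for a second parameter $\eta'$, and obtain
\[
\limsup_{\eps\to0}\eps G_{\rm in}\le\omega(\eta)+C(\eta)\Big(\omega(\eta')+\Lambda\,(\eta')^{-1/2}k^{-1/6}\Big).
\]
Now let $k\to\infty$, then $\eta'\to0$, and then $\eta\to0$.
\end{proof}

\section{The ghost particles}\label{sec:ghosts}

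In this section $k$ and $T\ge1$ are fixed and $\eps$ is small. Constants may depend on $k$ and $T$, but not on the window length $\theta$ that appears below.

\subsection{Construction of the ghosts}

A \emph{tree} is either an isolated label or an unordered pair of trees with disjoint label sets. Its mass $m_\tau$ is the sum of the masses of its labels. We consider only trees with $m_\tau\le k$, and these have at most $k$ labels. Two trees are \emph{disjoint} if they have no label in common.

To each tree $\tau$ we attach a birth time $b_\tau\in[t_0,\infty]$ and a \emph{ghost}, which is a ball of radius $\eps m_\tau^{1/3}$ that exists at all times $t\ge b_\tau$. The ghost of a single label is born at time $t_0$ and follows the free path of that label. If $\tau=\{\tau_1,\tau_2\}$, then $b_\tau$ is the first time at which the ghosts $\tau_1$ and $\tau_2$ both exist and touch, that is, intersect. The ghost $\tau$ is born at their center of mass. It then moves with the increments of $\sqrt{2a(m_\tau)}\,W^I$, where $I$ is its label set. The ghosts $\tau_1$ and $\tau_2$ are not removed.

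We shall use three properties.
\begin{enumerate}[label=(G\arabic*)]
\item Ghosts of pairwise disjoint trees are independent.
\item The birth time $b_\tau$ is a stopping time. After it, the ghost moves as a Brownian motion independent of $\mathcal F_{b_\tau}$, with diffusivity in the compact set $a([1,k])$.
\item From time $t_0$ on, a regular particle coincides with the ghost of its genealogical tree for as long as it is present.
\end{enumerate}
The first two hold because the ghost with label set $I$ depends only on the $W^J$ with $J\subset I$. The third follows by induction on the tree. Indeed, if two regular particles merge at a time $t>t_0$, they were disjoint at all earlier times at which both were present. So $t$ is the first contact time of their ghosts.

\subsection{Density and contact estimates}

\begin{lemma}\label{lm:visits}
For every cell $Q$ that meets $\{t\le T+1\}$, the expected number of ghosts that visit $Q$ is at most $C\eps^2$.
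\end{lemma}

\begin{proof}
We use induction on the number of labels. Let $Q=Q_{j,l}$ and $n=j+1$. We may assume $n\eps^2\ge t_0$, since no ghost exists before $t_0$. The isolated centers are $\eta_k\eps^{1/3}$-separated, and $\sqrt n\,\eps\ge\eps^{1/3}$. Applying Lemma \ref{lm:cells}(i) to the free paths, we find that the ghosts with one label contribute at most
\[
Cn^{-3/2}\sum_{i\ \text{isolated}}e^{-c|x_i-\eps l|^2/(n\eps^2)}\le Cn^{-3/2}\Big(\frac{\sqrt n\,\eps}{\eps^{1/3}}\Big)^3=C\eps^2.
\]

Assume the bound for ghosts with at most $n'$ labels. If a ghost with $n'+1$ labels is born in a cell $Q'$, each of its two parents visits one of a bounded number of cells near $Q'$ in the same time slice. By (G1) and the induction hypothesis, the expected number of such births in $Q'$ is at most $C\eps^4$. By (G2) and Lemma \ref{lm:cells}(i), the expected number of these ghosts that visit $Q$ is at most
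\[
C\eps^4\sum_{j'\le j}\ \sum_{l'\in\mathbb Z^3}(j-j'+1)^{-3/2}e^{-c|l-l'|^2/(j-j'+1)}\le C\eps^4(j+1)\le C\eps^2 .
\]
The induction ends after at most $k$ steps.
\end{proof}

\begin{lemma}\label{lm:contacts}
The expected number of ghosts born by time $T+1$ is at most $C/\eps$. Moreover, let $J\subset[t_0,T+1]$ be an interval of length $\theta\ge\eps^2$, and define:
\begin{itemize}
\item $P_J$, the number of pairs of disjoint ghosts that touch during $J$;
\item $Y_J$, the number of triples $(\tau,\tau',\tau'')$ of pairwise disjoint ghosts such that $\tau$ touches both $\tau'$ and $\tau''$ during $J$;
\item $Y'_J$, the number of pairs $(\tau,\tau')$ of disjoint ghosts that touch during $J$ and such that $\tau$ has at least two labels and $b_\tau\in J$.
\end{itemize}
Then $\E[P_J]\le C\theta/\eps$ and $\E[Y_J+Y'_J]\le C\theta^2/\eps$.
\end{lemma}

\begin{proof}
Let $V_\tau$ be the number of cells that the ghost $\tau$ visits during $J$. Condition on this ghost. By (G1) and Lemma \ref{lm:visits}, the expected number of ghosts disjoint from $\tau$ that touch it during $J$ is at most $C\eps^2V_\tau$. The expected number of disjoint pairs of such ghosts is at most $(C\eps^2V_\tau)^2$. By (G2) and Lemma \ref{lm:cells}(ii),
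\begin{equation}\label{eq:V}
\E\big[(\eps^2V_\tau)^j\,\big|\,\mathcal F_{b_\tau}\big]\le C\theta^j\,\mathbf 1_{\{b_\tau\le T+1\}},\qquad j=1,2.
\end{equation}

Take first $J=[t_0,T+1]$. A ghost with several labels arises from a contact between two ghosts with fewer labels. So, by \eqref{eq:V}, the expected number of ghosts with at most $n+1$ labels born by time $T+1$ is at most $C$ times the corresponding number for $n$ labels. There are at most $\Lambda/\eps$ ghosts with one label, and the first claim follows.

For general $J$, summing \eqref{eq:V} over $\tau$ gives the bounds on $P_J$ and $Y_J$. At most $P_J$ ghosts with several labels are born during $J$. Summing \eqref{eq:V} over these gives $\E[Y_J']\le C\theta\,\E[P_J]$.
\end{proof}

Let $\cR_s$ denote the set of regular particles present at time $s$.

\begin{lemma}\label{lm:static}
Let $s\in[t_0,T]$.
\begin{enumerate}[label=(\roman*)]
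\item Let $B$ be a ball of radius at least $\eps$, and let $n$ be the number of particles of $\cR_s$ with center in $B$. Then $\E[n(n-1)\cdots(n-j+1)]\le(C|B|/\eps)^j$ for all $j\ge1$, with $C$ independent of $j$.
\item For every nonincreasing function $F\ge0$,
\[
\E\Big[\eps^2\sum_{p,q\in\cR_s,\ p\ne q}F(|x_p-x_q|)\Big]\le C\int_{\R^3}F(|y|)\,dy.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lm:visits}, the expected number of ghosts centered in $B$ at time $s$ is at most $C|B|/\eps$. Distinct particles of $\cR_s$ are ghosts of disjoint trees, so (i) follows from (G1).

In the same way, using the first claim of Lemma \ref{lm:contacts}, the expected number of pairs in $\cR_s$ at distance at most $\varrho$ is at most $C\varrho^3/\eps^2$ for $\varrho\ge\eps$. For $\varrho<\eps$ there are no such pairs, because the particles are disjoint. The layer cake formula gives (ii).
\end{proof}

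\subsection{The collision rate}

Define
\[
\kappa(z,m,m'):=\frac{m^{1/3}+m'^{1/3}}{|z|}\,\erfc\bigg(\frac{|z|}{\sqrt{4(a(m)+a(m'))}}\bigg).
\]
Since $\int_0^\infty u\erfc(u)\,du=1/4$, we have
\begin{equation}\label{eq:kappa}
\int_{\R^3}\kappa(z,m,m')\,dz=K(m,m').
\end{equation}
For $\theta\in(0,1)$, choose $\zeta_\theta\in C_c((0,\infty);[0,1])$ with $\zeta_\theta=1$ on $[\theta^{1/4},\theta^{-1/4}]$, and put $\kappa_\theta:=\zeta_\theta(|z|)\kappa$. Fix a function $\psi\in C_c^\infty([0,T)\times\R^3\times[1,\infty)^2)$ that is symmetric in the two masses. Constants may now depend on $\psi$. For $\nu\in\mathcal X$, set
\[
\cQ_\theta(\nu):=\frac12\int_0^T\!\!\iint\theta^{-3/2}\kappa_\theta\Big(\frac{x-y}{\sqrt\theta},m,m'\Big)\psi(s,x,m,m')\,\nu_s(dx,dm)\,\nu_s(dy,dm')\,ds.
\]
The integrand is continuous and compactly supported, so $\cQ_\theta$ is bounded and continuous on $\mathcal X$.

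\begin{proposition}\label{pr:rate}
For every $\theta\in(0,1)$,
\[
\limsup_{\eps\to0}\ \E\big|\langle\cC^\eps,\psi\rangle-\cQ_\theta(\nu^{\eps,k})\big|\le2\|\psi\|_\infty\,\beta_k+C\sqrt\theta.
\]
\end{proposition}

\begin{proof}
Assume $\eps^2\le\theta$. For $s\in[t_0,T]$, let $J=J_s:=(s,s+\theta]$. Let $A_s$ be $\eps$ times the sum of the values $\psi(t,x,m,m')$ over the regular mergers in $J$. For distinct $p,q\in\cR_s$, let $\sigma$ be the first time after $s$ at which their ghosts touch, and let $c$ be their center of mass at that time. Set
\[
\Xi_{pq}:=\mathbf 1_{\{\sigma\in J\}}\,\psi(\sigma,c,m_p,m_q),\qquad \tilde A_s:=\eps\sum_{\{p,q\}\subset\cR_s}\Xi_{pq}.
\]

\emph{Step 1: mergers and ghost contacts.} Let $X_s$ be the number of exceptional mergers in $J$. We claim that
\begin{equation}\label{eq:compare}
|A_s-\tilde A_s|\le\eps\|\psi\|_\infty\,(Y_J+Y_J'+X_s).
\end{equation}
By (G3), a merger in $J$ between two members of $\cR_s$ contributes the same term to both sums. Any other regular merger in $J$ has a participant that was created in $J$, so there are at most $Y_J'$ of these.

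It remains to count the pairs $\{p,q\}\subset\cR_s$ with $\sigma\in J$ that do not merge with each other. We discard those pairs for which one of the two ghosts also touches, during $J$, a third ghost disjoint from both. There are at most $Y_J$ of them. For each remaining pair, consider the first merger after time $s$ that involves $p$ or $q$. It occurs no later than $\sigma$. Say that it joins $p$ to a third particle $p'$, whose labels are then disjoint from those of $p$ and $q$. If $p'$ were regular, it would be a ghost and the pair would have been discarded. So $p'$ and the merger are exceptional. This merger determines $p$, which is its only regular participant. It also determines $q$, which is the only other member of $\cR_s$ whose ghost touches that of $p$ during $J$. Hence at most $X_s$ pairs remain, and \eqref{eq:compare} follows.

In $\theta^{-1}\int_{t_0}^TA_s\,ds$, a regular merger at a time $t\in[t_0+\theta,T]$ has weight exactly one. By Lemma \ref{lm:contacts}, the regular mergers before $t_0+\theta$ contribute at most $C\theta$ in expectation, and $\psi$ vanishes after time $T$. Moreover, $\theta^{-1}\int_{t_0}^TX_s\,ds$ is at most the total number of exceptional mergers. Combining \eqref{eq:compare}, Lemma \ref{lm:contacts} and Theorem \ref{thm:negligible}, we obtain
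\begin{equation}\label{eq:step1}
\limsup_{\eps\to0}\ \E\Big|\langle\cC^\eps,\psi\rangle-\frac1\theta\int_{t_0}^T\tilde A_s\,ds\Big|\le2\|\psi\|_\infty\beta_k+C\theta.
\end{equation}

\emph{Step 2: fluctuations.} Given $\mathcal F_s$, the ghosts of the particles in $\cR_s$ are independent Brownian motions. So $\Xi_{pq}$ and $\Xi_{p'q'}$ are conditionally independent unless the two pairs share a particle. For pairs that do share one, we bound the conditional covariance by the conditional expectation of $|\Xi_{pq}\Xi_{p'q'}|$ plus the product of the conditional expectations of $|\Xi_{pq}|$ and $|\Xi_{p'q'}|$. For $\psi\ge0$ the second term can be dropped. The general case reduces to this one, since $\psi$ is a difference of two bounded nonnegative functions and no smoothness is used in this step. Lemma \ref{lm:contacts} then gives
\begin{equation}\label{eq:step2}
\E\big|\tilde A_s-\E[\tilde A_s\,|\,\mathcal F_s]\big|^2\le C\eps^2\,\E[P_J+Y_J]\le C\eps .
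\end{equation}

\emph{Step 3: the conditional expectation.} Fix $p,q\in\cR_s$, and let $X^p$ and $X^q$ be the centers of their ghosts. Given $\mathcal F_s$, the processes
\[
X^p-X^q\qquad\text{and}\qquad Z:=\frac{a(m_q)X^p+a(m_p)X^q}{a(m_p)+a(m_q)}
\]
are independent Brownian motions, since they are jointly Gaussian and uncorrelated. The time $\sigma$ depends only on the first of them. The conditional probability $H_{pq}$ that $\sigma\in J$ is given by \eqref{eq:hit} with
\[
y=x_p-x_q,\qquad R=\eps(r_p+r_q),\qquad A=a(m_p)+a(m_q),
\]
where $x_p,x_q$ are the positions at time $s$. We have $|c-Z_\sigma|\le C\eps$ and $|Z_s-x_p|\le|x_p-x_q|$. On $\{\sigma\in J\}$, the mean of $|Z_\sigma-Z_s|$ given $\mathcal F_s$ and $\sigma$ is at most $C\sqrt\theta$. As $\psi$ is Lipschitz,
\[
\big|\E[\Xi_{pq}\,|\,\mathcal F_s]-H_{pq}\,\psi(s,x_p,m_p,m_q)\big|\le CH_{pq}\big(\sqrt\theta+|x_p-x_q|\big).
\]
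Let $z:=(x_p-x_q)/\sqrt\theta$, and replace $H_{pq}$ on the left by $\zeta_\theta(|z|)H_{pq}$. By \eqref{eq:hitbound}, the total error is then at most $C\eps\theta^{-1/2}F_\theta(|z|)$, where
\[
F_\theta(u):=u^{-1}\mathbf 1_{\{u\le\theta^{1/4}\}}+\sqrt\theta\,u^{-1}e^{-cu^2}
\]
with a smaller constant $c$. This function is nonincreasing, and $\int_{\R^3}F_\theta(|z|)\,dz\le C\sqrt\theta$. Lemma \ref{lm:static}(ii) therefore yields
\begin{equation}\label{eq:step3}
\E\bigg|\frac1\theta\E[\tilde A_s\,|\,\mathcal F_s]-\frac{\eps^2}2\sum_{p,q\in\cR_s,\ p\ne q}\frac{\zeta_\theta(|z|)H_{pq}}{\eps\theta}\,\psi(s,x_p,m_p,m_q)\bigg|\le C\sqrt\theta .
\end{equation}
For fixed $\theta$, formula \eqref{eq:hit} shows that
\[
\frac{\zeta_\theta(|z|)H_{pq}}{\eps\theta}-\theta^{-3/2}\kappa_\theta(z,m_p,m_q)\to0\qquad\text{as }\eps\to0,
\]
uniformly in the positions and in the masses $m_p,m_q\le k$. There are at most $\Lambda^2/\eps^2$ pairs, and $\kappa_\theta$ vanishes at $z=0$. So the integral over $s\in[t_0,T]$ of the second term in \eqref{eq:step3} equals $\cQ_\theta(\nu^{\eps,k})+o(1)$. Together with \eqref{eq:step1} and \eqref{eq:step2}, this proves the proposition.
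\end{proof}

\section{Proof of Theorem \ref{thm:collisions}}\label{sec:proof}

\emph{Step 1: compactness.} Let $\varphi\in C_c^\infty(S)$. By It\^o's formula and \eqref{eq:Lambda}, each of the processes $\langle\mu^\eps_t,\varphi\rangle$ and $\langle\nu^{\eps,k}_t,\varphi\rangle$ is the sum of two terms. One is a martingale with variance at most $C\eps t$. The other is bounded, and has bounded variation on $[0,T]$, with deterministic bounds independent of $\eps$. Since $BV(0,T)$ embeds compactly into $L^1(0,T)$, these processes are tight in $L^1(0,T)$ along any sequence $\eps\to0$. Using a countable dense set of functions $\varphi$, we see that $\mu^\eps$ and $\nu^{\eps,k}$ are tight in $\mathcal X$. The measures $\cC^\eps$ lie in a vaguely compact set. Hence, along a subsequence,
\[
\big(\mu^\eps,\cC^\eps,(\nu^{\eps,k})_{k\in\mathbb N}\big)\to\big(\mu,\cC,(\nu^k)_{k\in\mathbb N}\big)\quad\text{in law}.
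\]
The inequalities $\nu^k\le\nu^{k+1}\le\mu$ persist in the limit. The mass of an open set is lower semicontinuous under vague convergence, so Theorem \ref{thm:negligible} gives
\[
\E\int_0^T(\mu_t-\nu_t^k)(S)\,dt\le T\beta_k,\qquad \E\big[\cC(\{\max\{m,m'\}>k\})\big]\le\beta_k.
\]
Thus, almost surely, $\nu^k_t$ increases to $\mu_t$ for a.e.\ $t$, and $\cC$ does not charge infinite masses.

\emph{Step 2: densities.} Fix $k$ and $T$. For an open ball $B$, Lemma \ref{lm:static}(i) and Fatou's lemma give
\[
\E\int_0^T\nu^k_s\big(B\times[1,\infty)\big)^j\,ds\le T\,(C|B|)^j\qquad\text{for all }j\ge1.
\]
Letting $j\to\infty$, we find that almost surely $\nu^k_s(B\times[1,\infty))\le C|B|$ for a.e.\ $s\le T$ and all rational balls $B$. Therefore $\nu^k_s=f^k(s,x,dm)\,dx$, where $f^k(s,x,\cdot)$ is supported in $[1,k]$ and has mass at most $C$ for $s\le T$. The measures $f^k(s,x,\cdot)$ increase with $k$ for a.e.\ $(s,x)$. If $f$ denotes their limit, then $\mu_s=f(s,x,dm)\,dx$ for a.e.\ $s$.

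\emph{Step 3: identification of $\cC$.} Let $\psi\ge0$ be as in Proposition \ref{pr:rate}. Since $\cQ_\theta$ is bounded and continuous,
\begin{equation}\label{eq:limitrate}
\E\big|\langle\cC,\psi\rangle-\cQ_\theta(\nu^k)\big|\le2\|\psi\|_\infty\beta_k+C\sqrt\theta ,
\end{equation}
where $C$ depends on $k$. The substitution $y=x-\sqrt\theta z$ gives
\[
\cQ_\theta(\nu^k)=\frac12\int_{\R^3}\int_0^T\!\!\int_{\R^3}\iint\kappa_\theta(z,m,m')\,\psi(s,x,m,m')\,f^k(s,x,dm)\,f^k(s,x-\sqrt\theta z,dm')\,dx\,ds\,dz.
\]
For fixed $z\ne0$, the function $\kappa(z,\cdot)\psi$ is a uniform limit, for $m,m'\in[1,k]$, of finite sums of products $\psi_1(s,x,m)\psi_2(m')$ of continuous functions, all with support in a fixed compact set. The function $\int\psi_2(m')f^k(s,x,dm')$ is bounded, and translations are continuous in $L^1_{\rm loc}$. So the inner integrals converge as $\theta\to0$, for each $z\neq0$. They are dominated by $C|z|^{-1}e^{-c|z|^2}$. By \eqref{eq:kappa}, it follows that $\cQ_\theta(\nu^k)\to\langle\cC_{f^k},\psi\rangle$ almost surely and boundedly. Hence \eqref{eq:limitrate} implies
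\[
\E\big|\langle\cC-\cC_{f^k},\psi\rangle\big|\le2\|\psi\|_\infty\beta_k.
\]
As $k\to\infty$, the right-hand side tends to zero, while $\langle\cC_{f^k},\psi\rangle$ increases to $\langle\cC_f,\psi\rangle$. Thus $\langle\cC,\psi\rangle=\langle\cC_f,\psi\rangle$ almost surely. Both measures are symmetric in $(m,m')$ and carried by finite masses. Countably many choices of $T$ and $\psi$ therefore give $\cC=\cC_f$ almost surely. \qed

\section{Appendix}

Here we prove Theorem \ref{thm:uniqueness}. Throughout, $a(m)=a_0m^{-1/3}$.

\subsection{Bounds for weak solutions}

Define $P_t\varphi(x,m):=\int p^m_t(x-y)\varphi(y,m)\,dy$, where
\begin{equation}\label{eq:heat}
p^m_t(z):=(4\pi a_0t)^{-3/2}\,m^{1/2}\exp\Big(-\frac{m^{1/3}|z|^2}{4a_0t}\Big).
\end{equation}
Let $f$ be a weak solution. The measures $f_t$ and $\cC_f$ are finite, so \eqref{eq:weak} extends by approximation to the time-dependent test function $P_{t-s}\varphi$. This gives
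\begin{equation}\label{eq:mild}
\langle f_t,\varphi\rangle=\langle f_0,P_t\varphi\rangle+\int_{\{s\le t\}}[P_{t-s}\varphi]\,d\cC_f .
\end{equation}
Both sides are integrals of $\varphi$ against finite measures, so \eqref{eq:mild} holds for all bounded Borel functions $\varphi$.

The next lemma uses the monotonicity of $a^{3/2}$ times the heat kernel with respect to the diffusivity. This device is known from the work of Hammond and Rezakhanlou and of Norris; see \cite{H, N2}.

\begin{lemma}\label{lm:apriori}
Under the assumptions of Theorem \ref{thm:uniqueness}, every weak solution satisfies
\[
\langle f_t,m^{1/3}\rangle\le\langle f_0,m^{1/3}\rangle<\infty\quad\text{for all }t,
\qquad
\int m^{1/3}f(t,x,dm)\le\int m^{1/3}\,d\lambda_0\quad\text{for a.e.\ }(t,x).
\]
\end{lemma}

\begin{proof}
Let $\varphi(x,m):=\chi(x)\min\{m^{1/3},L\}$ with $\chi\ge0$ bounded. By \eqref{eq:heat}, the function $m\mapsto P_t\varphi(x,m)/m$ is nonincreasing. Hence $P_t\varphi$ is subadditive in $m$, that is, $[P_t\varphi]\le0$. So \eqref{eq:mild} gives $\langle f_t,\varphi\rangle\le\langle f_0,P_t\varphi\rangle$. Taking $\chi=1$ and letting $L\to\infty$ proves the first bound. For integrable $\chi$, \eqref{eq:dominated} gives $\langle f_0,P_t\varphi\rangle\le\|\chi\|_{L^1}\int m^{1/3}d\lambda_0$, which proves the second.
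\end{proof}

\subsection{Proof of Theorem \ref{thm:uniqueness}}

We use a duality argument of Holmgren type in a scale of spaces, as in Ovsyannikov's method \cite{O}. For $\pi/8\le\alpha\le\pi/4$, let
\[
\Sigma_\alpha:=\{m\in\mathbb C:\ |\arg m|<\alpha,\ \operatorname{Re}m>1/2\}.
\]
Let $\mathcal A_\alpha$ be the set of Borel functions $\varphi:\R^3\times\Sigma_\alpha\to\mathbb C$ that are holomorphic in $m$ and satisfy $|\varphi|\le|m|^{1/3}$. We extend $K(\cdot,m')$ and $p^m_t$ holomorphically to $m\in\Sigma_\alpha$. From \eqref{eq:heat} we get $\int|p^m_t|\,dz=\cos(\frac13\arg m)^{-3/2}\le2$. Hence $P_t\mathcal A_\alpha\subset2\mathcal A_\alpha$.

\emph{Step 1: the collision term.} Let $\pi/8\le\beta<\alpha$ and $\varphi\in\mathcal A_\alpha$. We claim that
\begin{equation}\label{eq:loss}
\big|K(m,m')\,[\varphi](x,m,m')\big|\le\frac{C}{\alpha-\beta}\,|m|^{1/3}m'^{1/3}\qquad\text{for }m\in\Sigma_\beta,\ m'\ge1.
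\end{equation}
Put $u:=\min\{|m|,m'\}\ge1/2$ and $v:=\max\{|m|,m'\}$. Then $|K|\le C(v/u)^{1/3}$, so it suffices to show that $|[\varphi]|\le Cu^{1/3}/(\alpha-\beta)$. This is clear if $v\le4$.

Let $v>4$, and consider the segment joining $m+m'$ to whichever of $m$ and $m'$ has modulus $v$. It has length $u$ and lies in $\Sigma_\beta\cap\{v\le|z|\le2v\}$. Around each of its points $z$, the disc of radius $(\alpha-\beta)|z|/4$ is contained in $\Sigma_\alpha$. By Cauchy's estimate, $|\partial_m\varphi|\le Cv^{-2/3}/(\alpha-\beta)$ on the segment. The remaining term of $[\varphi]$ has modulus at most $u^{1/3}$. Therefore
\[
|[\varphi]|\le\frac{Cuv^{-2/3}}{\alpha-\beta}+u^{1/3}\le\frac{Cu^{1/3}}{\alpha-\beta},
\]
and \eqref{eq:loss} follows.

\emph{Step 2: identity \eqref{eq:mild} holds for $\varphi\in\mathcal A_\alpha$.} For real $m\ge1$, Cauchy's estimate gives $|P_t\varphi|\le Cm^{1/3}$ and $|\partial_mP_t\varphi|\le Cm^{-2/3}$. These bounds are preserved, uniformly in $L\ge1$, when we multiply by a smooth cut-off $\zeta(m/L)$, and this multiplication commutes with $P_t$. As in Step 1, they imply
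\[
K\,\big|[\zeta(\cdot/L)P_t\varphi]\big|\le C(mm')^{1/3}.
\]
By Lemma \ref{lm:apriori}, the right-hand side is integrable against $f(s,x,dm)f(s,x,dm')\,dx\,ds$ on bounded time intervals. So we may apply \eqref{eq:mild} to $\zeta(\cdot/L)\varphi$ and let $L\to\infty$.

\emph{Step 3: iteration.} Let $f$ and $\tilde f$ be two weak solutions with datum $f_0$. Set $g:=f-\tilde f$ and $\bar f:=(f+\tilde f)/2$. We may assume that the second bound of Lemma \ref{lm:apriori} holds for $\bar f$ at every $(s,x)$. By \eqref{eq:mild} and the symmetry of $K\,[\,\cdot\,]$ in $(m,m')$, every $\varphi\in\mathcal A_\alpha$ satisfies
\[
\langle g_t,\varphi\rangle=\int_0^t\langle g_s,\varphi_s\rangle\,ds,\qquad
\varphi_s(x,m):=\int K(m,m')\,[P_{t-s}\varphi](x,m,m')\,\bar f(s,x,dm').
\]
By \eqref{eq:loss}, we have $\varphi_s\in\frac{C_0}{\alpha-\beta}\mathcal A_\beta$, where $C_0$ depends only on $a_0$ and $\int m^{1/3}d\lambda_0$. Moreover, for all $s$ and all $\varphi$ in any of the sets $\mathcal A_\beta$,
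\[
|\langle g_s,\varphi\rangle|\le C_1:=2\langle f_0,m^{1/3}\rangle.
\]
We iterate $n$ times, lowering the angle from $\pi/4$ to $\pi/8$ in equal steps. For $\varphi\in\mathcal A_{\pi/4}$ this gives
\[
|\langle g_t,\varphi\rangle|\le C_1\Big(\frac{8C_0n}{\pi}\Big)^n\frac{t^n}{n!}\le C_1\Big(\frac{8eC_0t}{\pi}\Big)^n .
\]
Letting $n\to\infty$, we obtain $\langle g_t,\varphi\rangle=0$ for $t\le t_1:=\pi/(16eC_0)$. The functions $\chi(x)e^{-\gamma m}$, with $\chi$ bounded and $\gamma>0$, are multiples of elements of $\mathcal A_{\pi/4}$, and they determine finite signed measures on $S$. Thus $g_t=0$ on $[0,t_1]$. The constants $C_0$ and $C_1$ do not depend on time, so the argument can be repeated on $[t_1,2t_1]$, and so on. \qed

\begin{thebibliography}{99}

\bibitem{B} M. Ba\c{s}tu\u{g}. Homogenization of the random Neumann sieve problem under minimal assumptions on the size of the perforations. arXiv:2512.14384, 2025.

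\bibitem{FL} N. Fournier and Ph. Lauren\c{c}ot. Well-posedness of Smoluchowski's coagulation equation for a class of homogeneous kernels. \emph{J. Funct. Anal.}, 233:351--379, 2006.

\bibitem{GHV} A. Giunti, R. H\"ofer, and J. J. L. Vel\'azquez. Homogenization for the Poisson equation in randomly perforated domains under minimal assumptions on the size of the holes. \emph{Comm. Partial Differential Equations}, 43:1377--1412, 2018.

\bibitem{Gl} J. Glimm. Solutions in the large for nonlinear hyperbolic systems of equations. \emph{Comm. Pure Appl. Math.}, 18:697--715, 1965.

\bibitem{H} A. Hammond. Coagulation and diffusion: a probabilistic perspective on the Smoluchowski PDE. \emph{Probab. Surv.}, 14:205--288, 2017.

\bibitem{HR} A. Hammond and F. Rezakhanlou. The kinetic limit of a system of coagulating Brownian particles. \emph{Arch. Ration. Mech. Anal.}, 185:1--67, 2007.

\bibitem{LN} R. Lang and X. X. Nguyen. Smoluchowski's theory of coagulation in colloids holds rigorously in the Boltzmann--Grad limit. \emph{Z. Wahrsch. Verw. Gebiete}, 54:227--280, 1980.

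\bibitem{N1} J. R. Norris. Brownian coagulation. \emph{Commun. Math. Sci.}, 2(suppl.\ 1):93--101, 2004.

\bibitem{N2} J. R. Norris. Measure solutions for the Smoluchowski coagulation--diffusion equation. arXiv:1408.5228, 2014.

\bibitem{O} L. V. Ovsyannikov. A singular operator in a scale of Banach spaces. \emph{Dokl. Akad. Nauk SSSR}, 163:819--822, 1965.

\bibitem{R} F. Rezakhanlou. The coagulating Brownian particles and Smoluchowski's equation. \emph{Markov Process. Related Fields}, 12:425--445, 2006.

\bibitem{Sm} M. von Smoluchowski. Drei Vortr\"age \"uber Diffusion, Brownsche Molekularbewegung und Koagulation von Kolloidteilchen. \emph{Phys. Z.}, 17:557--571, 585--599, 1916.

\bibitem{Sz} A.-S. Sznitman. Propagation of chaos for a system of annihilating Brownian spheres. \emph{Comm. Pure Appl. Math.}, 40:663--690, 1987.

\bibitem{YRH} M. R. Yaghouti, F. Rezakhanlou, and A. Hammond. Coagulation, diffusion and the continuous Smoluchowski equation. \emph{Stochastic Process. Appl.}, 119:3042--3080, 2009.

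\end{thebibliography}

\end{document}
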